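# Long-Time Tails in the Motion of Rigid Bodies Immersed in a Boltzmann Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finitely many rigid bodies of arbitrary Lipschitz shape that translate, rotate and exchange heat freely in an infinite three-dimensional expanse of hard-sphere gas. The gas obeys the nonlinear Boltzmann equation with diffuse reflection. For small data we prove global existence and show that, in every solution, each body has velocity $\frac23(4\pi\eta t)^{-3/2}\mathcal P+O(t^{-2})$. Here $\mathcal P$ is the total momentum and $\eta$ is the viscosity. Angular velocities are $O(t^{-5/2})$, and we find the exact coefficient for a ball. A specularly reflecting plane wall doubles the tail of the tangential velocity and reduces the normal velocity to $O(t^{-5/2})$.

## 1. Introduction

Suppose that a rigid body floating in an infinite expanse of rarefied gas is given a small push and is then left alone. If the drag were proportional to the present velocity $V(t)$, this velocity would decay exponentially. The gas, however, keeps a record of the earlier motion, and we ask what law of decay this memory produces.

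The question has been studied in detail for free molecular flow, where the memory is carried by molecules that hit the body more than once. Caprino, Marchioro and Pulvirenti [7] proved that a specularly reflecting body driven by a constant force approaches its terminal velocity like $t^{-(d+2)}$ in dimension $d$. The same rate holds without the force [6], and diffuse reflection gives $t^{-(d+1)}$ [3]; see also [5, 9]. Koike [18] showed that a plane wall behind the driven body changes the rate to $t^{-(d-1)}$.

In a real gas the mean free path is finite, and collisions between molecules eventually destroy this mechanism. Scattering by a thermally agitated background restores exponential decay [19]. Intermolecular collisions conserve momentum, though, and computations of Tsuji and Aoki [21] for a plate on a spring in a BGK gas indicate a new power law, $t^{-3/2}$. For the Boltzmann equation, the closest theorem we know is due to Chang, Duan and Liu [8]. They prove global well-posedness and exponential relaxation for a piston closing a bounded one-dimensional column of gas. They name the infinite gas and multi-dimensional gas–structure interaction as the two main directions for further work.

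We treat in this paper the fully coupled problem in an infinite three-dimensional gas, for any number of bodies, any Lipschitz shapes and any fixed Knudsen number. For small data we show that global solutions exist and that
$$V(t)=\frac{2}{3}\frac{\mathcal P}{(4\pi\eta t)^{3/2}}+O(t^{-2}).$$
Thus collisions make the decay slower than in free molecular flow, and the leading term depends on the bodies only through the total momentum $\mathcal P$. We also find the tails of the temperature and of the spin of a ball, and the effect of a plane wall.

These laws have long been expected. The $t^{-3/2}$ tail goes back to Alder and Wainwright [2]. The translational and rotational coefficients were derived from linearized hydrodynamics in [1, 11, 17]. For Navier–Stokes fluids there are rigorous results on a disk in the plane [12], on a solid in space [13] and on a point mass on the line [20]; see [4] for further references. We know of no earlier derivation of such a tail from the nonlinear Boltzmann equation.

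Stability of a Boltzmann gas outside a fixed convex obstacle goes back to Ukai and Asano [23]. Like them, we compare with the whole-space problem, whose spectral theory is in [10, 22]. We also adapt Guo's $L^2$–$L^\infty$ method [16] and the use of Schauder's theorem for the motion of the body, as in [18]. A coupled energy for gas and piston appears in [8]. The new step is Proposition 4.8, which shows that the bodies and the gas around them settle into a common local equilibrium. It is deduced from a Liouville theorem and needs no derivatives of the distribution function.

## 2. Mathematical Formulation of the Problem

We choose units in which the equilibrium is $\mu(\xi)=(2\pi)^{-3/2}e^{-|\xi|^2/2}$ and the mean free path is of order one. The sizes of the bodies are arbitrary.

Let $\mathcal B_1(0),\dots,\mathcal B_N(0)\subset\mathbb R^3$ be bounded Lipschitz domains with disjoint closures. The $i$-th body has mass $m_i>0$, centre of mass $X_i$, positive definite inertia tensor $J_i$, heat capacity $c_i>0$ and uniform temperature $1+\theta_i$. It moves according to
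$$\mathcal B_i(t)=X_i(t)+O_i(t)\big(\mathcal B_i(0)-X_i(0)\big),\qquad \dot X_i=V_i,\qquad \dot O_iy=\omega_i\times O_iy,$$
with $O_i(0)=I$ and $J_i(t)=O_iJ_i(0)O_i^T$. We write $U=(V_i,\omega_i,\theta_i)_{1\le i\le N}$. The gas occupies $\Omega(t)=\mathbb R^3\setminus\bigcup_i\overline{\mathcal B_i(t)}$, and $\Omega(0)$ is assumed connected.

The distribution function $F(t,x,\xi)$ satisfies
$$DF:=\partial_tF+\xi\cdot\nabla_xF=\iint|(\xi-\xi_*)\cdot\mathbf s|\,\big[F(\xi')F(\xi_*')-F(\xi)F(\xi_*)\big]\,d\mathbf s\,d\xi_*,\tag{2.1}$$
where $\mathbf s\in S^2$, $\xi'=\xi-[(\xi-\xi_*)\cdot\mathbf s]\mathbf s$ and $\xi_*'=\xi+\xi_*-\xi'$.

On $\partial\mathcal B_i(t)$, let $\mathbf n$ be the unit normal pointing into the gas, and put
$$u=V_i+\omega_i\times(x-X_i),\qquad \sigma=(\xi-u)\cdot\mathbf n,\qquad \sigma_-=\max(-\sigma,0).$$
Diffuse reflection means that
$$F=M_U\int\sigma_-F\,d\xi\quad\text{for }\sigma>0,\qquad M_U=\frac{1}{2\pi(1+\theta_i)^2}\exp\Big(-\frac{|\xi-u|^2}{2(1+\theta_i)}\Big).\tag{2.2}$$
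With $\mathcal E_i=\frac12m_i|V_i|^2+\frac12\omega_i\cdot J_i\omega_i+c_i\theta_i$, the balance of momentum, angular momentum and energy reads
$$\frac{d}{dt}\big(m_iV_i,\;J_i\omega_i,\;\mathcal E_i\big)=-\int_{\partial\mathcal B_i(t)}\int\big(\xi,\;(x-X_i)\times\xi,\;\tfrac12|\xi|^2\big)\,\sigma F\,d\xi\,dS.\tag{2.3}$$

Write $F=\mu+\sqrt\mu f$. By the divergence theorem, $F$ may be replaced by $\sqrt\mu f$ in (2.3). Put
$$j[f]=\int\sigma_-\sqrt\mu f\,d\xi,\qquad \mathcal Rf=\mu^{-1/2}M_U\,j[f].$$
Then (2.1) and (2.2) become
$$Df+Lf=\Gamma(f,f),\qquad f=\mathcal Rf+(\mathcal R\sqrt\mu-\sqrt\mu)\quad\text{for }\sigma>0.\tag{2.4}$$
Here $L=\nu-K$ is the linearized collision operator. The quadratic term splits into gain and loss as $\Gamma(f,g)=\Gamma_+(f,g)-\nu_gf$, where $\nu_g=\iint|(\xi-\xi_*)\cdot\mathbf s|(\sqrt\mu g)(\xi_*)\,d\mathbf s\,d\xi_*$.

**Notation.** We write $\langle t\rangle=1+|t|$, and suprema of measurable functions are essential suprema. The product and norm of $L^2_\xi$ are $(\cdot|\cdot)$ and $|\cdot|_2$, and $\|\cdot\|_p$ is the norm of $L^p_x(L^2_\xi)$. With $w=(1+|\xi|^2)^{3/2}$, let
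$$|f|_w=\sup_\xi w|f|,\qquad \|f\|_w=\sup_x|f|_w,\qquad \|f\|_{\rm ul}=\sup_y\|\mathbf 1_{|x-y|<1}f\|_2 .$$
A function of $(t,x,\xi)$ is called *bounded* if $|f|_w$ is bounded. A second subscript, as in $\|f\|_{w,\Lambda}$, restricts a norm to $|x|<\Lambda$. Functions on $\Omega(t)$ are extended by zero.

We recall some standard facts [14, 16]. The operator $L$ is self-adjoint, with null space $\mathcal N=\operatorname{span}\{1,\xi,|\xi|^2\}\sqrt\mu$. If $P$ is the orthogonal projection onto $\mathcal N$, then
$$\nu_0\langle\xi\rangle\le\nu\le C\langle\xi\rangle,\qquad (Lf|f)\ge c\,|\nu^{1/2}(I-P)f|_2^2,\tag{2.5}$$
with $\nu_0,c>0$. The operator $K$ is bounded for both $|\cdot|_2$ and $|\cdot|_w$. The viscosity and the thermal diffusivity are the positive numbers
$$\eta=(v_1|L^{-1}v_1),\quad \kappa=\tfrac1{10}(v_2|L^{-1}v_2),\qquad v_1=\xi_1\xi_2\sqrt\mu,\quad v_2=\xi_1(|\xi|^2-5)\sqrt\mu .$$
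The next lemma is proved in Section 5.1.

**Lemma 2.1.** *For each $\epsilon>0$ there is a finite set $\mathcal F_\epsilon\subset C_c^\infty(\mathbb R^3)$ such that*
$$|Kf|_w\le\epsilon|f|_w+\sum_{\varphi\in\mathcal F_\epsilon}|(f|\varphi)|.\tag{2.6}$$
*Moreover, $P\Gamma(f,f)=0$ and*
$$|\Gamma_+(f,g)|_w\le C|f|_w|g|_w,\qquad |\nu_g|\le C\nu|g|_2,\tag{2.7}$$
$$|\nu^{-1}\Gamma(f,f)|_2\le C|f|_2^2,\qquad |\Gamma(f,f)|_2\le C|f|_w|f|_2.\tag{2.8}$$

Finally we explain the boundary values. Let $\mathcal D=\{(t,x):t_0<t<t_1,\ x\in\Omega(t)\}$. Its lateral boundary $\Sigma$ is a Lipschitz hypersurface. On $\Sigma$, the map $(t,x)\mapsto x-t\xi$ has Jacobian $|\sigma|$ with respect to $dS\,dt$. By the area formula, almost every characteristic line meets $\Sigma$ finitely many times, entering $\mathcal D$ where $\sigma>0$ and leaving it where $\sigma<0$. Null sets of such lines correspond to null sets of $\Sigma\times\mathbb R^3$.

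If $f$ and $\nu^{-1}Df$ are bounded, then $f$ is Lipschitz along almost every characteristic segment. It therefore has traces on $\Sigma$ and at every time, with the same bound as $f$. Green's formula
$$\frac d{dt}\int_{\Omega(t)}\int\varphi f=\int_{\Omega(t)}\int D(\varphi f)+\int_{\partial\Omega(t)}\int\sigma\varphi f\tag{2.9}$$
holds for test functions $\varphi$, and also with $f^2$ in place of $f$.

## 3. Main Theorems

A pair $(f,U)$ is a *solution* on $[0,T]$ if the following conditions hold:

- $U$ is Lipschitz, $\theta_i>-1$, and the bodies do not touch.
- $f$ is bounded and $F\ge0$.
- Equation (2.1) holds in distributions, while (2.2), (2.3) and the initial condition hold for the traces.

A global solution is a solution on every $[0,T]$. For initial data $U(0)$ and $F_0=\mu+\sqrt\mu f_0\ge0$, put
$$\gamma=|U(0)|+\|f_0\|_w+\|\langle x\rangle f_0\|_1.$$
The excess mass, momentum and energy of the whole system are
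$$(\mathcal M,\mathcal P,\mathcal E)=\int_{\Omega(0)}\int\big(1,\xi,\tfrac12|\xi|^2\big)(F_0-\mu)\,d\xi\,dx+\sum_i\big(0,m_iV_i(0),\mathcal E_i(0)\big).$$
Below, $\gamma_0$ and $C$ are positive constants depending only on the bodies and their initial positions.

**Theorem 3.1.** *There is $\gamma_0$ such that a global solution exists whenever $\gamma\le\gamma_0$. Every global solution with such data satisfies*
$$|U(t)|+\|f(t)\|_w\le C\gamma\langle t\rangle^{-3/2},\qquad \|f(t)\|_2\le C\gamma\langle t\rangle^{-3/4}.\tag{3.1}$$

**Theorem 3.2.** *Let $\gamma\le\gamma_0$. Every global solution satisfies, for $t\ge1$ and all $i,i'$,*
$$\Big|V_i(t)-\frac{2\,\mathcal P}{3(4\pi\eta t)^{3/2}}\Big|+\Big|\theta_i(t)-\frac{2\mathcal E-5\mathcal M}{5(4\pi\kappa t)^{3/2}}\Big|\le\frac{C\gamma}{t^2},\tag{3.2}$$
$$|\omega_i(t)|+|V_i(t)-V_{i'}(t)|\le\frac{C\gamma}{t^{5/2}}.\tag{3.3}$$

**Remark 1.** Let one body of mass $m$ be started with velocity $V_0$ in a gas at equilibrium. Then $\mathcal P=mV_0$, so the body eventually moves in the direction of the push, with speed of exact order $t^{-3/2}$. A specularly reflecting cylinder in free molecular flow instead reverses its direction, and its speed decays like $t^{-5}$ [6].

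The coefficient has a simple meaning. One third of the momentum leaves with the sound wave. The rest diffuses over a volume $(4\pi\eta t)^{3/2}$, and the bodies drift with the resulting flow.

**Remark 2.** We do not prove uniqueness. As in [7, 18], the asymptotic laws are shown for all solutions. The proof uses that the system is isolated, so external forces and bodies held at a fixed temperature are not covered. The constants $\gamma_0$ and $C$ come from a compactness argument and are not explicit.

The exponent in (3.3) is optimal, as the next theorem shows.

**Theorem 3.3.** *Suppose that there is one body, a ball centred at $X(t)$ with scalar inertia tensor $J$, and that $\gamma\le\gamma_0$. For any global solution, let $X_\infty=\lim_{t\to\infty}X(t)$ and*
$$\mathcal L=J\omega(0)+m(X(0)-X_\infty)\times V(0)+\int_{\Omega(0)}\int(x-X_\infty)\times\xi\,(F_0-\mu)\,d\xi\,dx .$$
*Then*
$$\omega(t)=\frac{\pi\mathcal L}{(4\pi\eta t)^{5/2}}+o(t^{-5/2}).$$

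We also treat the geometry of [18]. Write vectors as $x=(x_1,x_\perp)$.

**Theorem 3.4.** *Let the closures of the bodies lie in $\{x_1>0\}$. Let the gas fill the rest of this half-space, with $F(t,x,\xi)=F(t,x,(-\xi_1,\xi_\perp))$ on $x_1=0$. Define $\gamma$ and $\mathcal P$ from the data in the half-space. Then Theorem 3.1 remains true, and for $t\ge1$*
$$\Big|V_{i,\perp}(t)-\frac{4\,\mathcal P_\perp}{3(4\pi\eta t)^{3/2}}\Big|\le\frac{C\gamma}{t^2},\qquad |V_{i,1}(t)|\le\frac{C\gamma}{t^{5/2}}.$$

## 4. Proof of the Theorems

### 4.1. Strategy of the Proof

We first estimate $f$ along characteristics and construct local solutions (Sections 4.2 and 4.3). Next we replace the bodies by a localized source in the whole space. This source carries no net mass, momentum or energy, so its influence in $L^2$ decays at the integrable rate $t^{-5/4}$ (Section 4.4).

From this integrability we deduce that the linearized problem has no nonzero solution that stays bounded, with bounded energy, for all negative times. Compactness then turns this Liouville theorem into a contraction estimate near the bodies (Section 4.5). We apply the estimate to the difference between the solution and a uniform equilibrium $\phi(t)$ determined by the far field. The difference is $O(t^{-5/2})$, and the leading term of $\phi(t)$ is explicit (Section 4.6).

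We fix a *reference configuration* of the bodies, which is the initial one except in Section 4.8. Its gas region is $\Omega_0$, and its bodies lie in $\{|x|<R-1\}$. Let $\Delta(t)$ be the distance of $(X_i(t),O_i(t))_i$ from its reference value.

A motion with continuous $U$ is *admissible* if $\Delta+|U|\le\delta_0$. The small constant $\delta_0$ is fixed in Lemma 4.1. In an admissible motion the bodies stay uniformly apart and inside $\{|x|<R\}$, and
$$|M_U-\sqrt{2\pi}\mu|\le C|U|e^{-|\xi|^2/3},\qquad |\mathcal R\sqrt\mu-\sqrt\mu|_w\le C|U|.$$
We also fix an even function $\beta\in C_c^\infty((-1,1))$ with $0\le\beta\le1$ and $\beta=1$ on $[-\frac12,\frac12]$.

### 4.2. Analysis of the Characteristics

Consider an admissible motion on $[t_0,t_1]$. For $x_*\in\mathbb R^3$ and $\lambda=\nu_0/4$, define
$$\rho(t,x)=e^{-\lambda(t_1-t+|x-x_*|)}.\tag{4.1}$$
By (2.5), $\rho(t,x)\le e^{\nu(\xi)\tau/4}\rho(t-\tau,x-\tau\xi)$ for $\tau\ge0$. We study the problem
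$$Df+\alpha f=h\quad\text{in }\mathcal D,\qquad f=\mathcal Rf+r\quad\text{for }\sigma>0.\tag{4.2}$$
Here $f(t_0)$, $r$ and $\nu^{-1}h$ are bounded, $\alpha\ge0$, and $\alpha/\nu\in L^\infty$. Let $f^0$ be the solution of the same problem with the term $\mathcal Rf$ deleted. It is given by integration along characteristics.

**Lemma 4.1.** *There are $\delta_0,\tau_0>0$ with the following property. Suppose that either*

*(a) $\alpha\ge\nu/2$, and $\rho$ equals $1$ or the weight (4.1); or*

*(b) $t_1-t_0\le\tau_0$ and $\rho=1$.*

*Then (4.2) has a unique bounded solution, which is nonnegative if the data are. It satisfies*
$$\sup\rho|f-f^0|_w\le C\sup_\Sigma\rho\,|j[f^0]|,\tag{4.3}$$
$$\sup\rho|f|_w\le C\big(\sup\rho|f(t_0)|_w+\sup\rho|r|_w+H\big),\tag{4.4}$$
*where $H=\sup\rho|\nu^{-1}h|_w$ in case (a) and $H=\int_{t_0}^{t_1}\|h\|_w\,dt$ in case (b).*

*Proof.* Let $(t_b,x_b)$ be the point where the backward characteristic from $(t,x,\xi)$ leaves $\mathcal D$. Problem (4.2) is equivalent to
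$$f=f^0+\mathbf 1_{t_b>t_0}\,e^{-\int_{t_b}^t\alpha}\,\mu^{-1/2}\big(M_U\,j[f]\big)(t_b,x_b).$$
It thus reduces to the equation $j=j[f^0]+\mathcal Tj$ on $\Sigma$, where
$$\mathcal Tj(t,x)=\int\sigma_-\mathbf 1_{t_b>t_0}\,e^{-\int_{t_b}^t\alpha}\,(M_U\,j)(t_b,x_b)\,d\xi .$$
We show that $\mathcal T$ is a strict contraction for the norm $\sup\rho|j|$.

Each boundary point of a body is the vertex of a truncated exterior cone of fixed size, attached to that body. Its axis $\mathbf e$ satisfies $\mathbf e\cdot\mathbf n\ge c>0$. Let $\Xi$ be a ball of small fixed radius about $-\mathbf e$. For $\xi\in\Xi$ and small $\delta_0$, the backward characteristic has velocity close to $\mathbf e$ in the frame of the body. It therefore stays in the cone, and away from the other bodies, for a fixed time $\tau_0$. Also $\sqrt{2\pi}\int_\Xi(\xi\cdot\mathbf n)_-\mu\,d\xi\ge c_0>0$. Neither $\tau_0$ nor $c_0$ depends on $\delta_0$.

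The factor
$$\mathbf 1_{t_b>t_0}\,e^{-\int_{t_b}^t\alpha}\,\rho(t,x)/\rho(t_b,x_b)$$
never exceeds $1$. On $\Xi$ it is at most $e^{-\lambda\tau_0}$ in case (a), and it vanishes in case (b). Since $\sqrt{2\pi}\int(\xi\cdot\mathbf n)_-\mu\,d\xi=1$, we get
$$\|\mathcal T\|\le1-c_0(1-e^{-\lambda\tau_0})+C\delta_0<1$$
for small $\delta_0$. The Neumann series gives existence, uniqueness, positivity and (4.3). The function $f^0$ satisfies (4.4) by direct integration, and hence so does $f$. ∎

The next lemma controls $f$ by local averages of finitely many velocity moments.

**Lemma 4.2.** *There is a finite set $\mathcal F\subset C_c^\infty(\mathbb R^3)$ with the following property. Let $f$ be a bounded solution of $Df+Lf=h$ in $\mathcal D$, with $f=\mathcal Rf+r$ for $\sigma>0$. Extend $f$ by zero outside $\mathcal D$, and for $t_0\le t\le t_1$ put*
$$f^*(t,x)=\sum_{\varphi\in\mathcal F}\int_{|s-t|<1}\int_{|y-x|<1}|(f(s,y)|\varphi)|\,dy\,ds .$$
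*Then, for the weight (4.1),*
$$\sup\rho|f|_w\le C\big(\sup\rho|f(t_0)|_w+\sup\rho|r|_w+\sup\rho|\nu^{-1}h|_w+\sup\rho f^*\big).\tag{4.5}$$
*Both $\mathcal F$ and $C$ are independent of $t_0,t_1,x_*$ and the motion.*

*Proof.* Let $Z=\sup\rho|f|_w$, and let $Z_0$ be the sum of the first three suprema on the right of (4.5). Apply Lemma 4.1(a) with $\alpha=\nu$ and source $h+Kf$. This gives
$$Z\le CZ_0+C\sup\rho|Kf|_w .$$

Let $\mathcal I$ be the contribution of $Kf$ to $f^0$, so that $\rho|f^0-\mathcal I|_w\le CZ_0$. For almost every $(t,x)$ in $\mathcal D$ or in $\Sigma$,
$$\rho(t,x)\int|\mathcal I|e^{-|\xi|^2/8}d\xi\le\int_0^{t-t_0}e^{-\lambda\tau}\int(\rho|Kf|_w)(t-\tau,x-\tau\xi)\,e^{-|\xi|^2/8}\,d\xi\,d\tau .$$
The part $\tau<\epsilon$ is at most $C\epsilon Z$. For $\tau>\epsilon$, use (2.6) and substitute $y=x-\tau\xi$. The resulting kernel
$$\mathbf 1_{\tau>\epsilon}\,e^{-\lambda\tau}\tau^{-3}e^{-|x-y|^2/(8\tau^2)}$$
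has summable suprema over unit cubes in $(\tau,y)$. The whole integral is therefore at most $C\epsilon Z+C_\epsilon\sup\rho f^*$, where we take $\mathcal F=\mathcal F_\epsilon$.

Since $\sigma_-\sqrt\mu\le Ce^{-|\xi|^2/8}$, this also bounds $\rho|j[\mathcal I]|$. Then (4.3) yields
$$\sup\rho\int|f|e^{-|\xi|^2/8}d\xi\le Z_1:=CZ_0+C\epsilon Z+C_\epsilon\sup\rho f^* .$$
Using (2.6) again, with a parameter $\epsilon'$, we obtain $Z\le CZ_0+C\epsilon'Z+C_{\epsilon'}Z_1$. Choose first $\epsilon'$ and then $\epsilon$ small, and absorb the terms containing $Z$. ∎

**Lemma 4.3.** *Consider admissible motions on $[t_0,t_1]$ for which the positions and $U$ converge uniformly. Let $f_n$ and $\nu^{-1}Df_n$ be bounded in the corresponding domains, locally in $x$ and uniformly for large $n$. Along a subsequence:*

1. *$f_n\to f$ locally weakly-$*$.*
2. *The traces, carried to $\partial\Omega_0$ by the rigid motions, converge weakly-$*$ to the trace of $f$.*
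3. *$(f_n|\varphi)\to(f|\varphi)$ in $L^1_{\rm loc}([t_0,t_1]\times\mathbb R^3)$ for every $\varphi\in C_c^\infty(\mathbb R^3)$.*
4. *$\Gamma(f_n,f_n)\to\Gamma(f,f)$ in distributions.*

*Proof.* Extract weak-$*$ limits of $f_n$, $Df_n$ and the traces. Passing to the limit in (2.9) identifies the limit of the traces, because $\sigma\ne0$ almost everywhere.

The averaging lemma [15] states that if $g$ and $Dg$ belong to $L^2(\mathbb R\times\mathbb R^3\times\mathbb R^3)$, then $(g|\varphi)\in H^{1/2}_{t,x}$, with a corresponding bound. Applied after a cutoff, it gives assertion 3 on compact subsets of the limiting domain $\mathcal D$. The uniform bound takes care of the rest.

Finally,
$$(\Gamma(f,f)|\varphi)=\iint b(\xi,\xi_*)(wf)(\xi)(wf)(\xi_*)\,d\xi\,d\xi_*$$
for some $b\in L^1(\mathbb R^6)$. Approximating $b$ by finite sums of products of test functions reduces assertion 4 to assertion 3. ∎

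We shall also use a weighted energy inequality. By (2.5), $\int|\xi|f^2d\xi\le C(Lf|f)+C|f|_2^2$. Let $\varpi=e^{-\delta|x-x_*|}$, where $0<\delta\le\delta_*$ and $\delta_*$ is a small constant. Then (2.9) gives, for solutions of $Df+Lf=h$,
$$\frac d{dt}\int\varpi|f|_2^2+\int\varpi(Lf|f)\le\int\varpi\big(C\delta|f|_2^2+2(h|f)\big)+\int_{\partial\Omega(t)}\int\varpi\sigma f^2 .\tag{4.6}$$
In the whole space the same inequality holds, without the last term, for $L^2$ solutions.

### 4.3. Local Solutions

**Proposition 4.4.** *Let $z(t)=|U(t)|+\|f(t)\|_w$. There are $\delta_1,\tau_1,C_1>0$ such that, for data at time $t_0$ with $F\ge0$, $\Delta\le\delta_0/2$ and $z\le\delta_1$, a solution exists on $[t_0,t_0+\tau_1]$. Every solution satisfies on this interval*
$$z(t)\le C_1z(t_0),\qquad \|f(t)\|_2\le C_1\big(z(t_0)+\|f(t_0)\|_2\big).\tag{4.7}$$

*Proof.* Take $\tau_1\le\tau_0$ and write the equation as
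$$Df+(\nu+\nu_f)f=Kf+\Gamma_+(f,f).\tag{4.8}$$
Here $\nu+\nu_f\ge0$, because $F\ge0$. Solving (2.3) for $\dot U$ gives $|\dot U|\le Cz$ while the motion is admissible. During that time, Lemma 4.1(b) and (2.7) give
$$z(t)\le Cz(t_0)+C\int_{t_0}^t(z+z^2)\,ds.$$
For small $\delta_1$ and $\tau_1$ this implies the first bound in (4.7), and by continuity of $U$ the motion stays admissible. The second bound follows from (4.6), (2.8) and Gronwall's inequality, on letting $\delta\to0$.

For existence, let $\mathcal K$ be the compact convex set of functions $U$ with the given value at $t_0$ and Lipschitz constant at most $\delta_1/\tau_1$. They define admissible motions. Fix $U\in\mathcal K$ and let
$$\mathcal S=\{f:\ \sup_t\|f\|_w\le C_2\delta_1,\ \ \mu+\sqrt\mu f\ge0\}.$$
For $f\in\mathcal S$, let $\tilde f$ solve
$$D\tilde f+(\nu+\nu_f)\tilde f=Kf+\Gamma_+(f,f),$$
with the given initial value and the boundary condition in (2.4).

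If $C_2\delta_1$ is small, then $\nu+\nu_f\ge\nu/2$, so both cases of Lemma 4.1 apply. The function $\sqrt\mu+\tilde f$ solves (4.2) with $r=0$ and $h=\Gamma_+(\sqrt\mu+f,\sqrt\mu+f)\ge0$. Hence it is nonnegative. Moreover,
$$\sup_t\|\tilde f\|_w\le C\delta_1+C\tau_1C_2\delta_1,\qquad \sup_t\|\tilde f_1-\tilde f_2\|_w\le C(\tau_1+C_2\delta_1)\sup_t\|f_1-f_2\|_w .$$
In the second estimate we used case (a) for the source $\nu_{f_1-f_2}\tilde f_2$ and case (b) for the other sources. Choose $C_2$ large, and then $\tau_1$ and $\delta_1$ small. The map is then a contraction of $\mathcal S$, so (2.4) has exactly one solution $f_U\in\mathcal S$.

Insert $(f_U,U)$ into the expression for $\dot U$ obtained from (2.3), and integrate from $t_0$. The resulting function $\tilde U$ has Lipschitz constant at most $C\delta_1$, so it belongs to $\mathcal K$ if $\tau_1$ is small.

If $U_n\to U$ in $\mathcal K$, Lemma 4.3 and (2.9) show that every limit point of $f_{U_n}$ is a solution of (2.4) in $\mathcal S$ with the given initial value. It therefore equals $f_U$. Convergence of the traces gives $\tilde U_n\to\tilde U$ pointwise, and hence uniformly. Schauder's theorem now provides a fixed point of $U\mapsto\tilde U$. ∎

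### 4.4. Reduction to the Whole Space

Let $E(t)$ be the semigroup generated by $-\xi\cdot\nabla_x-L$ on $L^2(\mathbb R^3\times\mathbb R^3)$. With $\hat h(k)=\int e^{-ik\cdot x}h\,dx$, put
$$[h]=\sup_{0<|k|\le1}\big(|k|^{-1}|P\hat h(k)|_2+|\nu^{-1}\hat h(k)|_2\big).$$
An element $q\in\mathcal N$ is determined by its *moments*, that is, its products with $(1,\xi,\frac12|\xi|^2)\sqrt\mu$. Let $q_0\in\mathcal N$ have moments $(\mathcal M,\mathcal P,\mathcal E)$, and put
$$\Phi(t)=\Big[\frac{2\,\mathcal P\cdot\xi}{3(4\pi\eta t)^{3/2}}+\frac{2\mathcal E-5\mathcal M}{5(4\pi\kappa t)^{3/2}}\,\frac{|\xi|^2-5}2\Big]\sqrt\mu .$$
In the next lemma, proved in Section 5.2, $\partial$ stands for any of $\partial_t$, $\nabla_x$ and $I-P$, and $\boldsymbol\delta$ is the Dirac mass at $x=0$.

**Lemma 4.5.** *We have $E(t)=G(t)+G^\sharp(t)$, where $\|G^\sharp(t)h\|_2\le Ce^{-ct}\|h\|_2$. The operator $G(t)$ preserves real functions and commutes with simultaneous orthogonal transformations of $x$ and $\xi$. The following estimates hold.*

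*(a) $\|Gh\|_2\le C\langle t\rangle^{-3/4}\|h\|_1$, $\ \|Gh\|_\infty\le C\langle t\rangle^{-3/2}\|h\|_1$, and $\|Gh\|_\infty\le C\langle t\rangle^{-3/4}\|h\|_2$.*

*(b) $\|Gh\|_2\le C\langle t\rangle^{-5/4}[h]$, $\ \|Gh\|_\infty\le C\langle t\rangle^{-2}[h]$, and $\|\partial Gh\|_\infty\le C\langle t\rangle^{-5/2}[h]$.*

*(c) If $h\in L^2$ and $Ph=0$, then*
$$\|Gh\|_\infty\le C\langle t\rangle^{-5/4}\|h\|_2,\quad \|\partial Gh\|_\infty\le C\langle t\rangle^{-7/4}\|h\|_2,\quad \|Eh\|_{\rm ul}\le C\langle t\rangle^{1/4}\|h\|_\infty .$$

*(d) The function $p_0(t)=G(t)(q_0\boldsymbol\delta)$ satisfies $\|p_0\|_\infty+\|\partial_tp_0\|_\infty\le C|q_0|_2$, and for $t\ge1$*
$$|p_0(t,x)-\Phi(t)|_2+|\partial_tp_0(t,x)|_2\le C|q_0|_2\langle x\rangle^3t^{-5/2}.$$

Choose a smooth radial function $\chi$ with values in $[0,1]$, equal to $0$ for $|x|\le R$ and to $1$ for $|x|\ge R+1$. Put $\zeta=(1-\chi)/\int(1-\chi)\,dx$. For a solution with admissible motion, let $q(t)\in\mathcal N$ have moments
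$$\int_{\Omega(t)}\int(1-\chi)\big(1,\xi,\tfrac12|\xi|^2\big)\sqrt\mu f\,d\xi\,dx+\sum_i(0,m_iV_i,\mathcal E_i).$$
We differentiate this using (2.9). The boundary fluxes of momentum and energy cancel by (2.3). The mass flux is $\int_{\partial\Omega(t)}u\cdot\mathbf n\,dS=0$, by (2.2). Hence
$$\dot q=-P\int(\xi\cdot\nabla\chi)f\,dx.$$

It follows that $g=\chi f+\zeta q$ solves, in the whole space,
$$Dg+Lg=S+\Gamma_\chi,\qquad \Gamma_\chi=\chi\Gamma(f,f),$$
where
$$S=S[f,q]=(\xi\cdot\nabla\chi)f-\zeta P\int(\xi\cdot\nabla\chi)f\,dx+(\xi\cdot\nabla\zeta)q .\tag{4.9}$$
For any $f$ and $q$, this source is supported in $|x|\le R+1$ and satisfies $P\int S\,dx=0$. Consequently
$$\|S\|_2+[S]\le C\big(\|f\|_{w,R+1}+|q|_2\big).\tag{4.10}$$

If $f\in L^\infty_tL^2$, integration along characteristics gives a Volterra equation for $g$. It is uniquely solvable because $K$ is bounded. Thus
$$g(t)=E(t-t_0)g(t_0)+\int_{t_0}^tE(t-s)(S+\Gamma_\chi)(s)\,ds .\tag{4.11}$$

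### 4.5. A Liouville Theorem and Relaxation near the Bodies

On $\partial\mathcal B_i$, put $W[U]=\big(u\cdot\xi+\frac12\theta_i(|\xi|^2-3)\big)\sqrt\mu$. This is linear in $U$. The linearized problem is
$$\begin{cases}Df+Lf=0,\\[2pt] f-W[U]=\mathcal R(f-W[U])\quad\text{for }\sigma>0,\\[2pt] (m_i\dot V_i,J_i\dot\omega_i,c_i\dot\theta_i)=-\displaystyle\int_{\partial\mathcal B_i}\int\big(\xi,(x-X_i)\times\xi,\tfrac12|\xi|^2\big)(\xi\cdot\mathbf n)\sqrt\mu f\,d\xi\,dS .\end{cases}\tag{4.12}$$
Unless stated otherwise, it is posed in $\Omega_0$, with $\sigma=\xi\cdot\mathbf n$ and with $\sqrt{2\pi}\mu$ in place of $M_U$. We speak of (4.12) *along a motion* when the domain, $\sigma$, $\mathcal R$, $X_i$ and $J_i$ are those of a given admissible motion. Errors in the three lines are measured by $|\nu^{-1}\cdot|_w$, $|\cdot|_w$ and $|\cdot|$, respectively.

For $\phi=\big(a+b\cdot\xi+\frac12\vartheta(|\xi|^2-3)\big)\sqrt\mu\in\mathcal N$, let $U_\phi$ be the state in which $(V_i,\omega_i,\theta_i)=(b,0,\vartheta)$ for every $i$. The local distance from this uniform equilibrium is
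$$A_\phi(t)=|U(t)-U_\phi|+\|f(t)-\phi\|_{w,R+1}.$$
We write $A=A_0$.

**Lemma 4.6.** *Let $(f,U)$ be a solution with admissible motion on some interval, and let $\phi\in\mathcal N$. Suppose that*
$$Y:=|\phi|_2+\sup_t\big(|U|+\|f\|_w\big)\le1.$$
*Then $(f-\phi,U-U_\phi)$ satisfies (4.12) along this motion, with errors at most $CY^2$.*

*Proof.* The first line follows from (2.7).

For the second, let $M$ be the Maxwellian with density $1+a$, velocity $u$ and temperature $1+\theta_i$. Both $F/\sqrt\mu$ and $M/\sqrt\mu$ are fixed by $\mathcal R$ on $\sigma>0$. By Taylor's formula, their difference is $f-\phi-W[U-U_\phi]+O(Y^2)$.

For the third, use $|\dot U|\le CY$ and $\sigma=\xi\cdot\mathbf n+O(Y)$ in (2.3). The function $\phi$ contributes nothing, because $\mathbf n$ and $(x-X_i)\times\mathbf n$ have zero integral over $\partial\mathcal B_i$. ∎

We call $(f_n,U_n)$ a *normalized sequence* if the following two conditions hold.

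- On $[-n,0]$ we have $|U_n|+\|f_n\|_{w,n}+\|f_n\|_{2,n}\le1$.
- The pair satisfies (4.12) on $[-n,0]$ for $|x|<n$, with errors tending uniformly to zero, along motions whose own $\Delta+|U|$ tends uniformly to zero.

The functions $U_n$ are then uniformly Lipschitz. By Lemma 4.3 and a diagonal argument, a subsequence converges to a solution of (4.12) on $(-\infty,0]$ with $|U|$, $\|f\|_w$ and $\|f\|_2$ bounded. We claim that
$$\text{if this limit is zero, then }\ |U_n(0)|+\|f_n(0)\|_{w,R+1}\to0\ \text{ along the subsequence.}\tag{4.13}$$

To see this, apply Lemma 4.2 to $\beta(|x|/n)f_n$ on $[-n,0]$, with $x_*=0$. The initial term is at most $e^{-\lambda n}$. The cutoff contributes $O(1/n)$ to $|\nu^{-1}h|_w$. The boundary term is at most $C\sup e^{\lambda t}|U_n(t)|+o(1)$, which tends to zero. The last term in (4.5) tends to zero by Lemma 4.3(3) and the decay of $\rho$. This proves (4.13).

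**Proposition 4.7.** *A solution of (4.12) on $(-\infty,0]$ with $\sup_t(|U|+\|f\|_w+\|f\|_2)<\infty$ is zero.*

*Proof.* We may assume that the supremum is at most $1$.

*Step 1: the energy decreases.* On the boundary let $v=f-W$, where $W=W[U]$. The boundary condition gives $v=v_0\sqrt\mu$ for $\xi\cdot\mathbf n>0$, with $v_0$ independent of $\xi$. It also gives $\int(\xi\cdot\mathbf n)\sqrt\mu v\,d\xi=0$. Therefore
$$\int(\xi\cdot\mathbf n)v^2d\xi=\int(\xi\cdot\mathbf n)(v-v_0\sqrt\mu)^2d\xi\le0 .$$
Next,
$$\int(\xi\cdot\mathbf n)W^2d\xi=2\theta_i\,u\cdot\mathbf n,\qquad \int(\xi\cdot\mathbf n)\sqrt\mu f\,d\xi=u\cdot\mathbf n,$$
and both have zero integral over $\partial\mathcal B_i$. Since $f^2=v^2+2Wf-W^2$, the third line of (4.12) yields
$$\int_{\partial\mathcal B_i}\int(\xi\cdot\mathbf n)f^2\le-\frac d{dt}\big(m_i|V_i|^2+\omega_i\cdot J_i\omega_i+c_i\theta_i^2\big).$$
Put
$$\mathcal H=\|f\|_2^2+\sum_i\big(m_i|V_i|^2+\omega_i\cdot J_i\omega_i+c_i\theta_i^2\big).$$
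Letting $\delta\to0$ in (4.6), we obtain for $s<t$
$$\mathcal H(t)+c\int_s^t\|(I-P)f\|_2^2\le\mathcal H(s).$$
As $\mathcal H$ is bounded, $\int_{-\infty}^0\|(I-P)f\|_2^2\,dt$ is finite.

*Step 2: $A(t)\to0$ as $t\to-\infty$.* For any $t_n\to-\infty$, the translates $(f,U)(t_n+\cdot)$ form a normalized sequence. By Step 1, any limit $(\bar f,\bar U)$ has the form $\bar f=(a+b\cdot\xi+d|\xi|^2)\sqrt\mu$, and $D\bar f=0$. The coefficients are square integrable on the connected exterior domain $\Omega_0$.

Compare powers of $\xi$ in $D\bar f=0$. The cubic terms give $\nabla d=0$, so $d=0$. The quadratic terms then say that $b$ has zero symmetric gradient. Thus $b$ is a rigid velocity field, so $b=0$. The linear terms give $\nabla a=0$, so $a=0$.

The boundary condition now forces $W[\bar U]$ to be a multiple of $\sqrt\mu$ on a half-space of velocities. Hence the temperatures in $\bar U$ vanish, and its rigid velocity fields vanish on the surfaces $\partial\mathcal B_i$. So $\bar U=0$, and (4.13) proves the assertion.

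*Step 3: no energy comes from the infinite past.* Construct $g$ as in Section 4.4, with $c_i\theta_i$ in place of $\mathcal E_i$. Formula (4.11) then holds with $\Gamma_\chi=0$. As $t_0\to-\infty$, its first term tends to zero in $\|\cdot\|_{\rm ul}$, by Lemma 4.5(a). By (4.10) and Lemma 4.5(b),
$$\|g(t)\|_2\le C\int_{-\infty}^t\langle t-s\rangle^{-5/4}A(s)\,ds\le C\sup_{s\le t}A(s).$$
Since $f=g$ for $|x|\ge R+1$, Step 2 shows that $\mathcal H(t)\to0$ as $t\to-\infty$. As $\mathcal H$ is nonnegative and nonincreasing, it vanishes identically. ∎

We return to the nonlinear problem.

**Proposition 4.8.** *For every $\epsilon>0$ there is $\Lambda\ge R+1$ with the following property. Let $(f,U)$ be a solution on $[t-\Lambda,t]$ and let $\phi\in\mathcal N$. Suppose that $\Delta\le1/\Lambda$ and $Y\le1/\Lambda$ on this interval, with $Y$ as in Lemma 4.6. Then*
$$A_\phi(t)\le\epsilon Z+\Lambda Y^2,\qquad Z=\sup_{[t-\Lambda,t]}\big(|U-U_\phi|+\|f-\phi\|_{w,\Lambda}+\|f-\phi\|_{2,\Lambda}\big).$$

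*Proof.* Otherwise there is a counterexample for each large integer $\Lambda=n$. Since $A_\phi(t)\le Z$, it satisfies $Z>0$ and $Y^2/Z\le1/n$. Translate $t$ to $0$ and divide $(f-\phi,U-U_\phi)$ by $Z$. By Lemma 4.6 we obtain a normalized sequence. Its limit is zero by Proposition 4.7. Then (4.13) contradicts $A_\phi(t)/Z>\epsilon$. ∎

### 4.6. The A Priori Estimate

For a solution on $[0,T]$, put
$$\mathcal X=\mathcal X(T)=\gamma+\sup_{t\le T}\Big[\langle t\rangle^{3/2}\big(|U|+\|f\|_w\big)+\langle t\rangle^{3/4}\|f\|_2\Big].$$

**Proposition 4.9.** *There are $\delta_2,C_3>0$, independent of $T$, such that $\mathcal X\le\delta_2$ implies $\mathcal X\le C_3\gamma$. In that case there is a function $\phi:[0,T]\to\mathcal N$ with*
$$A_{\phi(t)}(t)\le C\gamma\langle t\rangle^{-5/2},\qquad |\phi(t)-\Phi(t)|_2\le C\gamma t^{-2}\quad(t\ge1).\tag{4.14}$$

*Proof.* Since $\langle t\rangle^{-3/2}$ is integrable, $\Delta\le C\mathcal X$. So the motion is admissible if $\delta_2$ is small. By Lemma 2.1, $P\Gamma_\chi=0$ and
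$$[\Gamma_\chi]\le C\mathcal X^2\langle t\rangle^{-3/2},\qquad \|\Gamma_\chi\|_2\le C\mathcal X^2\langle t\rangle^{-9/4},\qquad \|\Gamma_\chi\|_\infty\le C\mathcal X^2\langle t\rangle^{-3}.\tag{4.15}$$

*Step 1: reduction to a local bound.* Let $\mathcal A=\sup_{t\le T}\langle t\rangle^{3/2}A(t)$. By (4.10), (4.11), (4.15) and Lemma 4.5(a), (b),
$$\langle t\rangle^{3/4}\|g(t)\|_2+\langle t\rangle^{3/2}\|g(t)\|_{\rm ul}\le C(\gamma+\mathcal A+\mathcal X^2).$$
The same bound holds for $f$, since $f=g$ for $|x|\ge R+1$. Apply Lemma 4.2 to (2.4) on $[0,t]$, for every $x_*$, and use $f^*(s,y)\le C\sup_{|s'-s|<1}\|f(s')\|_{\rm ul}$. This gives the same bound for $\langle t\rangle^{3/2}\|f(t)\|_w$. For small $\delta_2$ we conclude that
$$\mathcal X\le C(\gamma+\mathcal A).\tag{4.16}$$

*Step 2: the far field.* Let $\tau(t)=\frac12\min(t,t^{3/8})$, and define
$$p(t)=G(t)g(0)+\int_0^{t/2}G(t-s)S(s)\,ds+\int_0^{t-\tau(t)}G(t-s)\Gamma_\chi(s)\,ds .\tag{4.17}$$
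Put $\phi(t)=Pp(t,0)$. This is a Lipschitz function of $t$. We claim that
$$\begin{gathered}|\phi(t)|_2\le C\mathcal X\langle t\rangle^{-3/2},\qquad |\phi(t)-\Phi(t)|_2\le C\mathcal Xt^{-2}\quad(t\ge1),\\ |\dot\phi(t)|_2\le C\mathcal X\langle t\rangle^{-5/2},\qquad |p(t,x)-\phi(t)|_2\le C\mathcal X\langle x\rangle^3\langle t\rangle^{-5/2}.\end{gathered}\tag{4.18}$$
By Lemma 4.5(d), it suffices to show that
$$\|p-p_0\|_\infty\le C\mathcal X\langle t\rangle^{-2},\qquad \|\partial(p-p_0)\|_\infty\le C\mathcal X\langle t\rangle^{-5/2}.$$

Since $P\int g(0)\,dx=q_0$, we have $[g(0)-q_0\boldsymbol\delta]\le C\gamma$. Lemma 4.5(b) therefore handles the initial term. It also handles both integrals over $[0,t/2]$, because $[S]+[\Gamma_\chi]\le C\mathcal X\langle s\rangle^{-3/2}$.

On $[t/2,t-\tau]$ we use Lemma 4.5(c). The contribution to $p$ is at most $C\mathcal X^2\langle t\rangle^{-9/4}$. The contribution to $\partial p$ is at most
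$$C\mathcal X^2\int_{t/2}^{t-\tau}\langle t-s\rangle^{-7/4}\langle s\rangle^{-9/4}ds\le C\mathcal X^2\langle t\rangle^{-81/32},\tag{4.19}$$
and $81/32>5/2$. Finally, differentiating the endpoints in (4.17) gives terms bounded by $C\mathcal X\langle t\rangle^{-7/2}$ and $C\mathcal X^2\langle\tau\rangle^{-5/4}\langle t\rangle^{-9/4}$. This proves (4.18).

*Step 3: subtraction of the equilibrium.* Put
$$\bar{\mathcal A}=\sup_{t\le T}\langle t\rangle^{5/2}A_{\phi(t)}(t),$$
which is finite. Define $q_\phi$ as $q$ was defined, using $(\phi,U_\phi)$ in place of $(f,U)$ and omitting the kinetic energy of the bodies. The map $\phi\mapsto q_\phi$ is linear. It does not depend on $t$, because the bodies keep their volume and stay where $\chi=0$. Also $|q-q_\phi|_2\le C(A_\phi+|U|^2)$.

Let
$$\psi(t)=(\chi-1)\phi(t)+\zeta q_{\phi(t)},\qquad \bar S=S[f-\phi,\,q-q_\phi].$$
Then $L\psi=0$, and $S[\phi,q_\phi]=\xi\cdot\nabla\psi$ by (4.9). Hence
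$$(D+L)(g-\psi)=\bar S+\Gamma_\chi-\partial_t\psi.$$
Use Duhamel's formula for this equation on $[t/2,t]$, and (4.11) on $[0,t/2]$. The result is
$$g-\psi=p+I_0+I_1+I_2,\tag{4.20}$$
where
$$\begin{aligned}I_0&=\int_{t/2}^tE(t-s)\bar S\,ds,\\ I_1&=G^\sharp(t)g(0)+\int_0^{t/2}G^\sharp(t-s)S\,ds+\int_0^{t-\tau}G^\sharp(t-s)\Gamma_\chi\,ds+\int_{t-\tau}^tE(t-s)\Gamma_\chi\,ds,\\ I_2&=-E(t/2)\psi(t/2)-\int_{t/2}^tE(t-s)\partial_s\psi\,ds .\end{aligned}$$
These terms satisfy
$$\|I_0\|_2\le C(\bar{\mathcal A}+\mathcal X)\langle t\rangle^{-5/2},\quad \|I_1\|_{\rm ul}\le C\mathcal X\langle t\rangle^{-81/32},\quad \|I_2\|_{\rm ul}\le C\mathcal X\langle t\rangle^{-5/2}.\tag{4.21}$$
Indeed, the bound for $I_0$ follows from (4.10) and Lemma 4.5(b). The terms with $G^\sharp$ are at most $C\mathcal Xe^{-c\tau}$. The last term of $I_1$ is at most $C\mathcal X^2\langle\tau\rangle^{5/4}\langle t\rangle^{-3}$, by Lemma 4.5(c). The bound for $I_2$ follows from (4.18) and Lemma 4.5(a), since $\psi$ is supported in $|x|\le R+1$.

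*Step 4: absorption.* We estimate $f-\phi$ by $\bar{\mathcal A}$ for $|x|<R+1$. Elsewhere $f=g-\psi$, and we use (4.18), (4.20) and (4.21). For $t/2\le s\le t$, $y\in\mathbb R^3$ and $\Lambda\ge1$, this gives
$$|U(s)-U_{\phi(t)}|+\big\|\mathbf 1_{|x-y|<\Lambda}\big(f(s)-\phi(t)\big)\big\|_2\le\frac{C\bar{\mathcal A}+C_\Lambda(\langle y\rangle^3+t-s)\mathcal X}{\langle t\rangle^{5/2}}.\tag{4.22}$$
The coefficient of $\bar{\mathcal A}$ does not depend on $\Lambda$, because $I_0$ was estimated in $L^2$ of the whole space.

Now let $3t/4\le s\le t$. Apply Lemma 4.2 to $f-\phi(t)$ on $[t/2,s]$, with $x_*=y$. The initial term is at most $C\mathcal Xe^{-\lambda t/4}$. By Lemma 4.6,
$$|\nu^{-1}h|_w+|r|_w\le C|U-U_{\phi(t)}|+C\mathcal X^2\langle t\rangle^{-3}.$$
Using (4.22) with $\Lambda=1$ for this term and for the last term of (4.5), we find
$$\sup_{|x-y|<1}|f(s,x)-\phi(t)|_w\le C\,\frac{\bar{\mathcal A}+(\langle y\rangle^3+t-s)\mathcal X}{\langle t\rangle^{5/2}}.\tag{4.23}$$

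Thus, for $t\ge4\Lambda$, the quantity $Z$ of Proposition 4.8 with $\phi=\phi(t)$ satisfies
$$Z\le(C_4\bar{\mathcal A}+C_\Lambda\mathcal X)\langle t\rangle^{-5/2},$$
where $C_4$ is independent of $\Lambda$. Also $Y\le C\mathcal X\langle t\rangle^{-3/2}$.

Fix $\epsilon=1/(2C_4)$ and the corresponding $\Lambda$. Then reduce $\delta_2$ so that the hypotheses of Proposition 4.8 hold. For $t\ge4\Lambda$ we obtain
$$\langle t\rangle^{5/2}A_{\phi(t)}(t)\le\tfrac12\bar{\mathcal A}+C\mathcal X .$$
For $t\le4\Lambda$ the left side is at most $C\mathcal X$. Therefore $\bar{\mathcal A}\le C\mathcal X$.

*Step 5: conclusion.* By Step 4 and (4.18), for $t\ge1$,
$$A(t)\le A_{\phi(t)}(t)+C|\phi(t)|_2\le C\gamma t^{-3/2}+C\mathcal Xt^{-2}.$$
For any $T_1\ge1$, iteration of (4.7) gives $A(t)\le C_{T_1}\gamma$ when $t\le T_1$. Hence
$$\mathcal A\le C_{T_1}\gamma+CT_1^{-1/2}\mathcal X.$$
Insert this into (4.16) and fix $T_1$ large. We get $\mathcal X\le C_3\gamma$. Then (4.14) follows from Step 4 and (4.18). ∎

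### 4.7. Proof of Theorems 3.1, 3.2 and 3.4

By interpolation, $\|f_0\|_2\le C\gamma$. So $\mathcal X(0)\le C_3\gamma$, after enlarging $C_3$.

Suppose that a solution on $[0,T]$ has $\mathcal X(T)\le C_3\gamma$. If $\gamma_0$ is small, Proposition 4.4 extends it to $T+\tau_1$. By (4.7), every such extension satisfies
$$\mathcal X(T+\tau_1)\le C\mathcal X(T)\le\delta_2.$$
Proposition 4.9 restores the bound $C_3\gamma$. By induction, a global solution exists, and every global solution satisfies (3.1). This proves Theorem 3.1.

By (4.14), $|U(t)-U_{\phi(t)}|\le C\gamma\langle t\rangle^{-5/2}$. In the state $U_{\phi(t)}$ all bodies have the same velocity and no spin, which gives (3.3). The second bound in (4.14) and the formula for $\Phi$ give (3.2). This proves Theorem 3.2.

For Theorem 3.4, reflect the bodies and the gas in the plane $x_1=0$. The specular condition says exactly that the traces from the two sides of this plane agree. Solutions in the half-space therefore correspond to mirror-symmetric solutions in $\mathbb R^3$ with $2N$ bodies.

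Such solutions exist. Indeed, in Proposition 4.4 we may restrict $\mathcal K$ to symmetric motions. Then $f_U$ is symmetric by its uniqueness in $\mathcal S$, and so is $\tilde U$.

The doubled system has total momentum $(0,2\mathcal P_\perp)$, so (3.2) gives the tangential law. The velocities of a body and its mirror image differ by $(2V_{i,1},0)$, so (3.3) gives the normal bound. ∎

### 4.8. Proof of Theorem 3.3

By (3.1), the position and orientation of the ball converge. We take $X_\infty$ as the origin and the limiting configuration as the reference configuration. This changes $\gamma$ by a bounded factor. The proof of Proposition 4.9 used only the bound $\Delta\le C\mathcal X$ on the displacement, so all its estimates remain valid for small $\gamma_0$. In addition, now $\Delta(t)\to0$.

*Step 1: a symmetry projection.* Fix a unit vector $\mathbf e$. An orthogonal matrix $O$ acts by
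$$f(x,\xi)\mapsto f(O^Tx,O^T\xi),\qquad (V,\omega,\theta)\mapsto(OV,(\det O)O\omega,\theta).$$
On the compact group $\{O:O\mathbf e=\pm\mathbf e\}$, define a sign $\varsigma(O)$ by $(\det O)O\mathbf e=\varsigma(O)\mathbf e$. Let $\Theta$ be the Haar average of this action, weighted by $\varsigma$.

The projection $\Theta$ commutes with $P$, $E$, $G$ and radial multipliers, and it preserves solutions of (4.12). It sends $(V,\omega,\theta)$ to $(0,(\omega\cdot\mathbf e)\mathbf e,0)$. Functions in its range are invariant under rotations about $\mathbf e$ and odd under reflections in planes containing $\mathbf e$. Hence $\Theta$ annihilates every function of $\xi$ alone. In particular,
$$\Theta\phi=0,\qquad\Theta\psi=0,\qquad\Theta I_2=0,\qquad(\Theta p)(t,0)=0 .$$

*Step 2: the far field is a rigid rotation.* Put
$$\Psi=(\mathbf e\times x)\cdot\xi\sqrt\mu,\qquad \ell[h]=\int(h|\Psi)\,dx,\qquad \omega_*=\pi(4\pi\eta)^{-5/2}\,\mathcal L\cdot\mathbf e .$$
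In Section 5.3 we show that, if $\|\nu^{-1}h\|_1+\|\langle x\rangle Ph\|_1<\infty$, then
$$t^{5/2}\,\nabla_x\Theta G(t)h\to\pi(4\pi\eta)^{-5/2}\,\ell[h]\,\nabla_x\Psi\tag{4.24}$$
in $L^2_\xi$, locally uniformly in $x$.

Apply this to (4.17). On $[0,t/2]$, Lemma 4.5(b) permits dominated convergence. The remaining integral is negligible by (4.19), and $\ell[\Gamma_\chi]=0$. Since $(\Theta p)(t,0)=0$, we get
$$t^{5/2}\,\Theta p(t)\to\pi(4\pi\eta)^{-5/2}\Big(\ell[g(0)]+\int_0^\infty\ell[S]\,ds\Big)\Psi .$$

The terms containing $\zeta$ do not contribute to $\ell$, because $\zeta$ is radial and $\xi\cdot\nabla_x\Psi=0$. So $\ell[g(0)]=\ell[\chi f_0]$, and (2.3) and (2.9) give
$$\ell[S]=\ell[(\xi\cdot\nabla\chi)f]=-\frac d{dt}\Big(\ell[(1-\chi)f]+\mathbf e\cdot(J\omega+mX\times V)\Big).$$
The last bracket tends to zero by (3.1). Therefore, locally uniformly,
$$t^{5/2}\,\Theta p(t)\to\omega_*\Psi .\tag{4.25}$$

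*Step 3: the ball follows this rotation.* Let $t_n\to\infty$. For $-t_n/4\le s\le0$ put
$$(f_n,U_n)(s)=t_n^{5/2}\big(f(t_n+s)-\phi(t_n),\ U(t_n+s)-U_{\phi(t_n)}\big).$$
By (4.22) and (4.23), $|f_n|_w+|U_n|\le C(\langle x\rangle^3+|s|)$. By Lemma 4.6, the errors in (4.12) are $O(t_n^{-1/2})$. By Lemma 4.3, a subsequence converges to a solution $(f_\infty,U_\infty)$ of (4.12) on $(-\infty,0]$ with polynomial growth.

The rigid rotation $(\omega_*\Psi,(0,\omega_*\mathbf e,0))$ also solves (4.12). Hence so does
$$(\tilde f,\tilde U)=\Theta(f_\infty,U_\infty)-\big(\omega_*\Psi,(0,\omega_*\mathbf e,0)\big).$$
We check that this pair satisfies the hypothesis of Proposition 4.7.

- By (3.3), $\tilde U$ is bounded.
- For $|x|<R+1$, (4.14) shows that $f_\infty(s)$ differs from an element of $\mathcal N$ by a function bounded uniformly in $s$. As $\Theta$ annihilates $\mathcal N$, the function $\tilde f$ is uniformly bounded there.
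- For $|x|>R+1$, (4.20), (4.21) and (4.25) show that $\tilde f$ is the weak limit of $t_n^{5/2}\Theta I_0(t_n+\cdot)$. Together with the previous point, this gives $\sup_s\|\tilde f(s)\|_2<\infty$.
- Apply Lemma 4.2 to $\beta(|x|/n)\tilde f$ on $[-n,s]$, and let $n\to\infty$. The exponential weight removes the initial and cutoff terms, so $\sup_s\|\tilde f(s)\|_w<\infty$.

Thus $\tilde U(0)=0$, which means that $t_n^{5/2}\omega(t_n)\cdot\mathbf e\to\omega_*$ along the subsequence. Since the sequence $t_n$ and the vector $\mathbf e$ were arbitrary, the theorem follows. ∎

## 5. Appendix

We supply here the estimates that involve only the collision operator and the whole-space semigroup.

### 5.1. Proof of Lemma 2.1

The kernel $\mathsf k$ of $K$ is continuous off the diagonal and satisfies Grad's bounds [14, 16]:
$$|\mathsf k(\xi,\xi_*)|\le C\big(|\xi-\xi_*|+|\xi-\xi_*|^{-1}\big)e^{-|\xi-\xi_*|^2/8},\qquad \int|\mathsf k(\xi,\xi_*)|\frac{w(\xi)}{w(\xi_*)}\,d\xi_*\le\frac C{\langle\xi\rangle}.$$
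Hence $\xi\mapsto w(\xi)\mathsf k(\xi,\cdot)/w$ is continuous into $L^1$ and tends to zero at infinity. Its range has a finite $\epsilon$-net in $C_c^\infty$. Multiplying this net by $w$ gives $\mathcal F_\epsilon$ and (2.6).

The identity $P\Gamma(f,f)=0$ expresses the conservation laws. The bound for $\nu_g$ is the Cauchy–Schwarz inequality. The gain term is
$$\Gamma_+(f,g)=\iint|(\xi-\xi_*)\cdot\mathbf s|\sqrt{\mu(\xi_*)}\,f(\xi')g(\xi_*')\,d\mathbf s\,d\xi_* .$$
The measure $|(\xi-\xi_*)\cdot\mathbf s|\,d\mathbf s$ has mass $2\pi d$, where $d=|\xi-\xi_*|$. Under it, $\xi'$ and $\xi_*'$ are each uniformly distributed on a sphere of diameter $d$. The mean of $1/w$ over any such sphere is at most $C\min(1,d^{-2})$. Since $w(\xi)\le C(w(\xi')+w(\xi_*'))$, we obtain (2.7).

By the Cauchy–Schwarz inequality,
$$|\Gamma_+(f,f)|^2\le C\nu^2\iint|f(\xi')f(\xi_*')|^2\,d\mathbf s\,d\xi_* .$$
The map $(\xi,\xi_*)\mapsto(\xi',\xi_*')$ preserves measure, $\nu(\xi)\le C(\nu(\xi')+\nu(\xi_*'))$, and $|\nu f|_2\le C|f|_w$. These facts and the bound for $\nu_f$ give (2.8). ∎

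### 5.2. Proof of Lemma 4.5

We use the spectral theorem of Ellis and Pinsky [10] and the semigroup bounds of Ukai [22], in the following form. Let $\hat E(t,k)=\exp(-t(L+ik\cdot\xi))$, acting on $L^2_\xi$. There is a small $r_0\in(0,1)$ such that $\|\hat E(t,k)\|\le Ce^{-ct}$ for $|k|\ge r_0$. For $k=r\hat k$ with $|\hat k|=1$ and $-r_0\le r\le r_0$,
$$\hat E(t,k)=\sum_{j=1}^4e^{\lambda_j(r)t}\,\Pi_j(r,\hat k)+O(e^{-ct}).$$
The eigenvalues $\lambda_j$ and eigenprojections $\Pi_j$ are smooth in $r$, uniformly in $\hat k$. They satisfy $\lambda_j(0)=0$ and $\operatorname{Re}\lambda_j\le-cr^2$. The $\Pi_j(0,\hat k)$ are orthogonal projections with sum $P$. The branches are as follows.

- The sound branches have $\lambda_{1,2}'(0)=\pm i\sqrt{5/3}$.
- The shear branch has $\lambda_3=-\eta r^2+O(r^3)$, and $\Pi_3(0,\hat k)$ has range $\{b\cdot\xi\sqrt\mu:b\perp\hat k\}$.
- The thermal branch has $\lambda_4=-\kappa r^2+O(r^3)$, and the range of $\Pi_4(0,\hat k)$ is spanned by $(|\xi|^2-5)\sqrt\mu$.

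Let $G(t)$ be the Fourier multiplier with symbol $\beta(r/r_0)\sum_je^{\lambda_jt}\Pi_j$. The bound for $G^\sharp$ is immediate. The sum is the spectral part of $\hat E$ belonging to the eigenvalues near zero. It therefore depends only on $k$, and it inherits the reality and symmetry properties of $\hat E$.

The eigenvalue equation gives
$$\Pi_j=\Pi_jK(\nu+ik\cdot\xi+\lambda_j)^{-1}.$$
So $\Pi_j\nu$ extends to a bounded operator that is Lipschitz in $r$. Also
$$(I-P)\Pi_j(r)=(I-P)\big(\Pi_j(r)-\Pi_j(0)\big)\Pi_j(r).$$
Consequently
$$|\hat G(t,k)v|_2\le Ce^{-c|k|^2t}\big(|Pv|_2+|k|\,|\nu^{-1}v|_2\big),$$
and applying $\partial$ gains a further factor $|k|$. Plancherel's theorem, the Cauchy–Schwarz inequality and
$$\int_{|k|\le1}|k|^ae^{-c|k|^2t}dk\le C\langle t\rangle^{-(3+a)/2}$$
now give (a), (b), the first two bounds in (c) and the first bound in (d).

For the last bound in (c), fix $x_*$ and split $h=h_1+h_2$, where $h_1$ is the restriction of $h$ to $|x-x_*|\le C_5\langle t\rangle$. Then
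$$\|E(t)h_1\|_{\rm ul}\le C\langle t\rangle^{-5/4}\|h_1\|_2\le C\langle t\rangle^{1/4}\|h\|_\infty .$$
By (4.6) with $\delta=\delta_*$,
$$\int\varpi|E(t)h_2|_2^2\,dx\le e^{Ct}\int\varpi|h_2|_2^2\,dx\le C\|h\|_\infty^2,$$
provided that $C_5$ is large. This proves (c).

For (d), we let the radial variable run over the whole line:
$$p_0(t,x)=\frac1{2(2\pi)^3}\sum_j\int_{S^2}\int_{\mathbb R}\beta(r/r_0)\,e^{\lambda_j(r)t}\,e^{ir\hat k\cdot x}\,\Pi_j(r,\hat k)q_0\;r^2\,dr\,d\hat k .$$
For $j=1,2$ we have $|\lambda_j'|\ge c$. Three integrations by parts bound these terms, and their time derivatives, by $C|q_0|_2\langle x\rangle^3t^{-3}$.

For $j=3,4$, write $\lambda_j=-d_jr^2+d_j'r^3+O(r^4)$, with $d_3=\eta$ and $d_4=\kappa$. Then
$$e^{\lambda_jt}=e^{-d_jr^2t}(1+d_j'r^3t)+O\big((r^4t+r^6t^2)e^{-cr^2t}\big).$$
Expand $e^{ir\hat k\cdot x}\Pi_j(r,\hat k)$ to first order in $r$. The odd terms integrate to zero. The $j$-th contribution is therefore
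$$(4\pi d_jt)^{-3/2}\,\frac1{4\pi}\int_{S^2}\Pi_j(0,\hat k)q_0\,d\hat k+O\big(|q_0|_2\langle x\rangle^2t^{-5/2}\big).$$
The spherical means are $\frac23\mathcal P\cdot\xi\sqrt\mu$ for $j=3$ and $\frac1{10}(2\mathcal E-5\mathcal M)(|\xi|^2-5)\sqrt\mu$ for $j=4$. The leading terms thus add up to $\Phi(t)$. For these two branches a time derivative inserts the factor $\lambda_j=O(r^2)$, which gives $O(|q_0|_2t^{-5/2})$. ∎

### 5.3. Proof of (4.24)

Since $\Theta\Psi=\Psi$, we have $\ell[\Theta h]=\ell[h]$. We may therefore assume that $h=\Theta h$. Then $\hat h(0)=0$, and so $|\nu^{-1}\hat h(k)|_2\to0$ as $k\to0$.

By symmetry, $Ph=b_0(x)\Psi$ for a scalar function $b_0$ invariant under rotations about $\mathbf e$. Computing its first moments gives
$$P\hat h(k)=-\tfrac i2\,\ell[h]\,(\mathbf e\times k)\cdot\xi\sqrt\mu+o(|k|).$$
As $\mathbf e\times k\perp k$, the leading term lies in the range of $\Pi_3(0,\hat k)$. Using the Lipschitz bound for $\Pi_j\nu$, we obtain
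$$\hat G(t,k)\hat h(k)=-\tfrac i2\,\ell[h]\,\beta(|k|/r_0)\,e^{\lambda_3(|k|)t}\,(\mathbf e\times k)\cdot\xi\sqrt\mu+o(|k|)\,e^{-c|k|^2t},$$
uniformly in $t$. Multiply by $ik_le^{ik\cdot x}$, integrate, and rescale $k$ by $t^{-1/2}$. Dominated convergence and the identity
$$(2\pi)^{-3}\int k_lk_{l'}\,e^{-\eta|k|^2}dk=\frac{\delta_{ll'}}{2\eta(4\pi\eta)^{3/2}}$$
give (4.24). ∎
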